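\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\EE}{\mathcal E}
\newcommand{\eps}{\varepsilon}

\title{On self-similar solutions to the Cauchy problem for the Yang--Mills flow with large conical initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, in every dimension $n\ge4$, the cone over an arbitrary smooth connection on the sphere is the initial value of an expanding self-similar solution to the Yang--Mills flow. Its profile is smooth if $n=4$, and smooth outside a compact set of dimension at most $n-5$ otherwise. The construction also shows that the flow out of any non-minimizing Yang--Mills cone is not unique.
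\end{abstract}

\section{Introduction}

Let $G\subset O(m)$ be a compact Lie group and let $n\ge4$. We study the Yang--Mills flow of $G$-connections,
\begin{equation}\label{flow}
\partial_tA-d_A\phi=-d_A^*F_A\qquad\mbox{in }\R^n\times(0,\infty),
\end{equation}
with the initial condition
\begin{equation}\label{ic}
A(\cdot,0)=A_0 .
\end{equation}
Here $F_A=dA+A\wedge A$ is the curvature. The field $\phi$ is the time component of the connection, and locally it can be removed by a gauge transformation. The flow is invariant under the scaling
$$A(x,t)\to\lambda A(\lambda x,\lambda^2t),\qquad \phi(x,t)\to\lambda^2\phi(\lambda x,\lambda^2t).$$
Our initial data share this invariance. Namely, $A_0$ is a {\it cone}: the pullback, under $x\mapsto x/|x|$, of a smooth connection $a$ on a $G$-bundle over $S^{n-1}$. Thus $\iota_xF_{A_0}=0$, where $\iota_x$ is contraction with the position vector, and $|F_{A_0}|$ is homogeneous of degree $-2$. Cones are what asymptotically conical shrinking solitons, such as those in \cite{Weinkove}, leave behind at the singular time.

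The pullback of a connection $A$ on $\R^n$ under $(x,t)\mapsto x/\sqrt t$ solves (\ref{flow}) exactly when
\begin{equation}\label{exp}
d_A^*F_A=\tfrac12\,\iota_xF_A,\quad\mbox{that is,}\quad d_A^*(e^fF_A)=0,\quad f=|x|^2/4 .
\end{equation}
Solutions of (\ref{exp}) are called expanders. The question is whether every cone is the initial value of one.

For several other flows the corresponding question has been answered. Ilmanen \cite{Ilmanen} did this for the mean curvature flow by minimizing a weighted area, see also Ding \cite{Ding}. Jia and \v Sver\'ak \cite{JS} treated the Navier--Stokes equations by degree theory. Deruelle and Lamm \cite{DL} treated the harmonic map flow into hypersurfaces for null-homotopic Lipschitz data, with a singular set of codimension two.

For the Yang--Mills flow, the large expanders in the literature known to us are rotationally equivariant, so that (\ref{exp}) becomes an ordinary differential equation. This is the setting of Gastel's work on non-uniqueness \cite{Gastel}. The general theory of the Cauchy problem does not decide the question. The local theory of \cite{CCH} requires $F_{A_0}\in L^{n/2}$, which fails at the vertex of every non-flat cone. Weak solutions for data of finite energy are studied in \cite{Approx}, but without uniqueness there is no reason for a weak solution to be self-similar.

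Equation (\ref{exp}) is formally the Euler--Lagrange equation of $\int e^f|F_A|^2dx$. There are two obstacles to using this. The integral is infinite for every connection asymptotic to a non-flat cone. Moreover, for $n\ge5$ the problem is supercritical. For the unweighted energy on a bounded domain, Petrache and Rivi\`ere constructed partially regular minimizers in dimension five \cite{PR1} and a weakly closed class of connections in all dimensions \cite{PR2}. Caniato and Rivi\`ere \cite{CR} proved partial regularity of stationary weak connections in dimension five. We do not use these results.

Our plan is the following. Far from the origin every cone is small on the natural scale, and perturbation theory gives a connection $\bar A$ that solves (\ref{exp}) there up to a Gaussian error. We look for $A$ as $\bar A$ plus a correction which may be large, but has finite weighted energy. To find it we take a minimizing sequence for
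\begin{equation}\label{renorm}
\EE(A)=\int_{\R^n}e^f\big(|F_A|^2-|F_{\bar A}|^2\big)\,dx .
\end{equation}
Splittings into a perturbative part and a large part of finite energy are used for the Navier--Stokes equations in \cite{Calderon,SS}. Functionals like (\ref{renorm}) are known for other flows as relative expander entropies \cite{Deruelle,DS,BW}.

We turn to precise statements. By a $G$-bundle we mean a Euclidean vector bundle of rank $m$ with structure group $G$. We write $|F|^2=\sum_{i<j}|F_{ij}|^2$, with the Hilbert--Schmidt norm on matrices. Balls are denoted by $B(x,r)$, and $B(r)=B(0,r)$.

\begin{definition}\label{adm}
An admissible connection is a smooth $G$-connection $A$ on a $G$-bundle over $\R^n\setminus S$, where $S$ is compact, $\HH^{n-4}(S)=0$, and $|F_A|\in L^2_{loc}(\R^n)$. We call $S$ its singular set. For $n=4$ it is empty.
\end{definition}

\begin{definition}\label{defexp}
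An expander coming out of $A_0$ is an admissible connection $A$ which satisfies (\ref{exp}) on $\R^n\setminus S$ and has the following property. Outside some ball, after a smooth isomorphism of $G$-bundles, $\iota_x(A-A_0)=0$ and
\begin{equation}\label{asym}
|\nabla_{A_0}^j(A-A_0)|\le c_j|x|^{-3-j},\qquad j=0,1,2,\dots
\end{equation}
\end{definition}

\begin{remark}
For the corresponding flow, (\ref{asym}) reads $|\nabla^j_{A_0}(A(t)-A_0)|\le c_jt|x|^{-3-j}$ for $|x|\ge R\sqrt t$. So (\ref{ic}) holds in $C^\infty_{loc}(\R^n\setminus\{0\})$. The energy in $B(R\sqrt t)$ is a constant times $t^{(n-4)/2}$, so for $n\ge5$ none of it concentrates at the vertex.
\end{remark}

\begin{theorem}\label{existence}
Let $n\ge4$ and let $a$ be any smooth connection on any $G$-bundle over $S^{n-1}$. Then there is an expander coming out of the cone $A_0$ over $a$. Its singular set is empty if $n=4$, finite if $n=5$, and of Hausdorff dimension at most $n-5$ if $n\ge6$.
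\end{theorem}

\begin{remark}
If the bundle over $S^{n-1}$ is non-trivial, it does not extend to $\R^n$, and every expander is singular. So the statement for $n=5$ cannot be improved to smoothness, already for $G=SU(2)$.
\end{remark}

If $n\ge5$ and $A_0$ is a Yang--Mills connection, then $A_0$ itself is an expander, and it gives the static solution of (\ref{flow})--(\ref{ic}). We call $A_0$ {\it non-minimizing} if some admissible connection is isomorphic to $A_0$ outside a ball and has smaller energy in that ball.

\begin{theorem}\label{nonunique}
Let $n\ge5$ and let $A_0$ be a non-minimizing Yang--Mills cone. Then the expander in Theorem \ref{existence} can be chosen with $\iota_xF_A\not\equiv0$. In particular, (\ref{flow})--(\ref{ic}) has two self-similar solutions that are not gauge equivalent.
\end{theorem}

For minimal cones in the mean curvature flow, compare \cite{Ding}. The perturbative part of our construction is contained in the next statement.

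\begin{pro}\label{background}
There are $R_0>0$ and an admissible connection $\bar A$, smooth outside the origin, with the following properties. For $|x|\ge R_0$, it is defined on the bundle of $A_0$, it satisfies $\iota_x(\bar A-A_0)=0$ and (\ref{asym}), and
\begin{equation}\label{tau}
\tau:=d_{\bar A}^*F_{\bar A}-\tfrac12\iota_xF_{\bar A}\qquad\mbox{satisfies}\qquad \int_{|x|>R_0}e^f|\tau|^2dx<\infty .
\end{equation}
\end{pro}

Section 2 contains the estimates for $\EE$ and for its minimizing sequences. In Section 3 we pass to the limit away from the set where energy concentrates, and in Section 4 we bound the size of that set. Theorems \ref{existence} and \ref{nonunique} are proved in Sections 5 and 6, and Proposition \ref{background} in the Appendix.

\section{Energy Estimates}

Call a closed set {\it thin} if its $\HH^{n-3}$ measure is zero. If $S$ is compact, $\HH^{n-4}(S)=0$ and $p\notin S$, then the rays from $p$ that meet $S$ form a thin set. A compact thin set has zero capacity: there are smooth functions $0\le\chi\le1$ vanishing near it, with $1-\chi$ arbitrarily small in $W^{1,2}$. Hence an identity $d\omega=h$, with $\omega\in L^2_{loc}$ and $h\in L^1_{loc}$, that holds off a thin set also holds across it. We use this without further comment.

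Write $\bar F=F_{\bar A}$, and let $\bar E$ be the bundle of $\bar A$. Let $\mathcal A$ be the class of admissible connections that are isomorphic to $\bar A$ outside some ball. The bundle, the singular set and the ball may all vary. Then $\bar A\in\mathcal A$, and $\EE$ is finite on $\mathcal A$.

Let $\rho>R_0$ and $D=\{|x|>\rho\}$. Given $A\in\mathcal A$ on a bundle $E$, extend the isomorphism at infinity inwards by parallel transport along rays. This gives a smooth isomorphism $\theta:\bar E\to E$ of $G$-bundles over $D$ minus a thin set. Put
$$\alpha=\theta^*A-\bar A=\theta^{-1}\nabla\theta,\qquad \Phi=\theta^{-1}F_A\theta-\bar F=d_{\bar A}\alpha+\alpha\wedge\alpha .$$
Both vanish near infinity, and $\iota_x\alpha=0$.

\begin{pro}\label{coercive}
There are $\rho$ and $c$ such that, for all $A\in\mathcal A$,
\begin{equation}\label{coer}
\int_{B(\rho)}|F_A|^2dx+\int_De^f\big(|\Phi|^2+|x|^2|\alpha|^2\big)dx\le c\,(\EE(A)+c).
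\end{equation}
\end{pro}

\begin{proof}
Let $r=|x|$. Since $\iota_x\alpha=0$, we have $\iota_x\Phi=\nabla_{\partial_r}(r\alpha)$, the derivative being that of $\bar A$. So on almost every ray $h=r|\alpha|$ satisfies $|h'|\le r|\Phi|$. Let $\eta(r)\ge0$ be smooth and non-decreasing, and put $W=\eta e^fr^{n-1}$. Then $(W/r)'\ge W/2$, and
$$\frac12\int_\rho^\infty Wh^2dr\le\int_\rho^\infty(W/r)'h^2dr\le2\int_\rho^\infty Wh|\Phi|\,dr .$$
This gives the Hardy inequality
\begin{equation}\label{hardy}
\int_D\eta e^f|x|^2|\alpha|^2dx\le16\int_D\eta e^f|\Phi|^2dx ,
\end{equation}
in which $\eta=1$ is allowed.

Now fix such an $\eta$ with $\eta=0$ for $r\le\rho+1$ and $\eta=1$ for $r\ge\rho+2$. Integration by parts gives
\begin{align*}
\int\eta e^f(|F_A|^2-|\bar F|^2)dx={}&\int\eta e^f\big(|\Phi|^2+2\langle\bar F,\alpha\wedge\alpha\rangle\big)dx\\
&+2\int e^f\langle\eta\tau-\iota_{\nabla\eta}\bar F,\alpha\rangle dx .
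\end{align*}
We have $|\bar F|\le c|x|^{-2}$. By (\ref{hardy}), the term with $\alpha\wedge\alpha$ is at most $c\rho^{-4}\int\eta e^f|\Phi|^2dx$ in absolute value. We fix $\rho$ with $c\rho^{-4}\le1/2$ and obtain
\begin{equation}\label{outer}
\int\eta e^f(|F_A|^2-|\bar F|^2)dx\ge\frac12\int\eta e^f|\Phi|^2dx+2\int e^f\langle\eta\tau-\iota_{\nabla\eta}\bar F,\alpha\rangle dx .
\end{equation}
By (\ref{tau}) and (\ref{hardy}) with $\eta=1$, the last term is bounded in absolute value by $cY$, where $Y^2=\int_De^f|\Phi|^2dx$. The rest of $\EE$ carries the compactly supported weight $1-\eta$, and there we use $|F_A|^2\ge\frac12|\Phi|^2-|\bar F|^2$ on $D$. Altogether,
$$\EE(A)\ge\int_{B(\rho)}|F_A|^2dx+\tfrac12Y^2-cY-c .$$
Together with (\ref{hardy}), this proves (\ref{coer}).
\end{proof}

Thus $\inf_{\mathcal A}\EE$ is finite. From now on $A_k$, $k\ge1$, is a minimizing sequence, with bundles $E_k$, curvatures $F_k$, singular sets $S_k$, and associated $\theta_k,\alpha_k,\Phi_k$. We pass to subsequences freely. Put $\gamma_k=\EE(A_k)-\inf\EE\to0$. If $A'$ is admissible and coincides with $A_k$ outside a compact set $K$, then
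\begin{equation}\label{almost}
\int_Ke^f|F_k|^2dx\le\int_Ke^f|F_{A'}|^2dx+\gamma_k .
\end{equation}
By (\ref{coer}) we may assume that, as Radon measures,
$$|F_k|^2dx\rightharpoonup\mu,\qquad \sum_l\langle(F_k)_{il},(F_k)_{jl}\rangle\,dx\rightharpoonup T_{ij}.$$
The matrix $T$ is non-negative and has trace $2\mu$.

Suppose that $A_k^s$, $|s|\le1$, are compactly supported deformations of $A_k$ for which $\frac{d^2}{ds^2}\EE(A_k^s)$ is bounded uniformly in $s$ and $k$. Then (\ref{almost}) forces the first derivative at $s=0$ to tend to zero. We use two kinds of deformations.

First, let $b_k$ be smooth one-forms with values in the adjoint bundle of $E_k$, supported in a fixed ball and vanishing near $S_k$. Assume that $\|b_k\|_{L^\infty}+\|d_{A_k}b_k\|_{L^2}$ is bounded. Taking $A_k^s=A_k+sb_k$, we find
\begin{equation}\label{outervar}
\int e^f\langle F_k,d_{A_k}b_k\rangle\,dx\to0 .
\end{equation}
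Second, let $X\in C_0^\infty(\R^n;\R^n)$, and pull $A_k$ back by the flow of $e^{-f}X$. After a change of variables, the second derivative is bounded by the local energy. In the limit we get
\begin{equation}\label{stat}
\int{\rm div}\,X\,d\mu-2\int\partial_iX_j\,dT_{ij}=-\int x_iX_j\,dT_{ij}.
\end{equation}

This yields a version of Price's monotonicity formula \cite{Price}. Let $y=x-x_0$, let $\varphi$ be a non-increasing cut-off supported in $[0,1]$ and constant near $0$, and put $I(r)=\int\varphi(|y|/r)d\mu$. With $X=\varphi(|y|/r)y$, identity (\ref{stat}) becomes
\begin{equation}\label{price}
rI'-(n-4)I=2\int\frac{|\varphi'|}{r|y|}\,y_iy_j\,dT_{ij}+\int\varphi\,x_iy_j\,dT_{ij}.
\end{equation}
For $r\le1$ the last term is at least $-2(1+|x_0|)rI$. Therefore
\begin{equation}\label{mono}
e^{2(1+|x_0|)r}\,r^{4-n}\mu(B(x_0,r))\quad\mbox{is non-decreasing for }0<r\le1 .
\end{equation}
In particular, the density $\Theta(\mu,x)=\lim_{r\to0}r^{4-n}\mu(B(x,r))$ exists and is upper semicontinuous. We write $\ell(x)=(1+|x|)^{-1}$.

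\section{Weak Convergence}

The bundles $E_k$ vary, and the $A_k$ satisfy no equation. We therefore use a weak notion of convergence, in which frames are only approximately orthonormal.

\begin{definition}\label{weak}
Let $A$ be an $\mathfrak{so}(m)$-valued one-form in $L^2(U)$, where $U$ is a ball or a cube. We say that $A_k$ converges weakly to $A$ in $U$ if there are bundle maps $\sigma_k:U\times\R^m\to E_k$, smooth off thin sets and of operator norm at most one, such that
$$\sigma_k^*\sigma_k\to I,\qquad \nabla_{A_k}\sigma_k-\sigma_kA\to0\qquad\mbox{in }L^2(U).$$
\end{definition}

Here $\sigma_k^*$ is the adjoint. Note that $|\sigma_k\sigma_k^*-I|=|\sigma_k^*\sigma_k-I|$.

\begin{pro}\label{epsreg}
There are positive $\eps_0$, $\kappa$ and $c_j$, depending only on $n$ and $m$, with the following property. Suppose that $r\le\ell(x_0)$ and $\mu(B(x_0,r))<\eps_0r^{n-4}$. Then a subsequence of $A_k$ converges weakly in $B(x_0,\kappa r)$ to a smooth solution $A$ of (\ref{exp}). In that ball, $|\nabla^jA|\le c_jr^{-1-j}$ and
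\begin{equation}\label{curvconv}
\sigma_k^*F_k\sigma_k\rightharpoonup F_A\qquad\mbox{in }L^2 .
\end{equation}
\end{pro}

We need two known results. Let $Q=[0,1]^n$.

\medskip\noindent
{\it The Coulomb gauge} (Tao and Tian \cite[Section 4 and Corollary 3.4]{TT}; see also Meyer and Rivi\`ere \cite{MR}). Suppose that a smooth metric connection on $Q\times\R^m$ satisfies $\int_{B(x,r)\cap Q}|F|^2\le\eps r^{n-4}$ for all balls, with $\eps$ small enough. Then, in a suitable smooth orthonormal frame, its connection form $A$ satisfies
\begin{equation}\label{coulomb}
d^*A=0,\qquad\int_{B(x,r)\cap Q}\big(|\nabla A|^2+|A|^4\big)dx\le c\,\eps\,r^{n-4}\quad\mbox{for all balls}.
\end{equation}

\noindent
{\it The Fefferman--Phong inequality} \cite{Fefferman}. If $V\ge0$ and $\int_{B(x,r)}V^2\le\eps r^{n-4}$ for all balls in $\R^n$, then
\begin{equation}\label{FP}
\int Vu^2dx\le c\sqrt\eps\int|\nabla u|^2dx,\qquad u\in W^{1,2}(\R^n).
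\end{equation}

Smallness of $\mu$ says nothing about $A_k$ on very small scales, so the first result does not apply to $A_k$. The next lemma discards those scales. Its passage from an approximate cocycle to a projection is a familiar device in the theory of almost flat bundles, see for example \cite{CD}.

\begin{lemma}\label{smoothing}
Let $\eps$ and $\delta$ be smaller than a constant depending on $n$ and $m$. Let $A$ be an admissible connection on a bundle $E$ with
$$\int_{B(x,r)}|F_A|^2dx\le\eps r^{n-4}\qquad\mbox{for }x\in Q,\quad\delta\le r\le1 .$$
Then there are a smooth $\mathfrak{so}(m)$-valued form $\tilde A$ on $Q$ satisfying (\ref{coulomb}), and a bundle map $\sigma:Q\times\R^m\to E$, smooth off a thin set and of operator norm at most one, such that
$$\|\sigma^*\sigma-I\|_{L^2(Q)}+\|\nabla_A\sigma-\sigma\tilde A\|_{L^2(Q)}\le c\,\delta .$$
\end{lemma}

\begin{proof}
{\it Local frames.} Let $x_i$ be the points of $\delta\mathbb Z^n\cap Q$. Put $U_i=B(x_i,2n\delta)$, $U_i'=B(x_i,6n\delta)$ and
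$$e_i^2=\delta^{4-n}\int_{B(x_i,10n\delta)}|F_A|^2dx\le c\,\eps .$$
Write $i\sim j$ if $U_i$ meets $U_j$; then $U_i\subset U_j'$. Choose $\varphi_i\in C_0^\infty(U_i)$ with $\sum\varphi_i^2=1$ near $Q$ and $|\nabla^p\varphi_i|\le c\delta^{-p}$ for $p\le2$.

Transport an orthonormal frame along the rays from a regular point $p\in U_j'$. The resulting frame $s$ is smooth off a thin set, and
$$|\nabla_As|(x)\le c\,\delta\int_0^1|F_A|(p+t(x-p))\,dt .$$
Square this, integrate over $x\in U_j'$, and average over $p\in U_j'$. For $t\ge1/2$ integrate first in $x$, and for $t\le1/2$ first in $p$. For a suitable $p$ we obtain a frame $s_j$ with
$$\int_{U_j'}|\nabla_As_j|^2dx\le c\,\delta^2\int_{U_j'}|F_A|^2dx .$$

For $j\sim l$, the function $g_{jl}=s_j^*s_l$ belongs to $W^{1,2}(U_j'\cap U_l';O(m))$. Let $h_{jl}$ be a point of $O(m)$ nearest to its mean value, chosen so that $h_{lj}=h_{jl}^*$. If $i\sim j\sim l\sim i$, the Poincar\'e inequality gives
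\begin{equation}\label{poinc}
\int_{U_i}\big(\delta^2|\nabla_As_j|^2+|g_{jl}-h_{jl}|^2\big)dx\le c\,e_i^2\delta^n .
\end{equation}
Since $g_{jl}=g_{ji}g_{il}$, it follows that $|h_{jl}-h_{ji}h_{il}|\le ce_i$.

{\it A smooth bundle.} Let $\mathbb V=\bigoplus_j\R^m$, and let $M(x)$ be the symmetric operator on $\mathbb V$ with blocks $\varphi_j\varphi_lh_{jl}$. On $U_i\cap Q$ define $v_i=(\varphi_jh_{ji})_j:\R^m\to\mathbb V$. Then $v_i^*v_i=I$ and $v_i^*dv_i=\sum\varphi_jd\varphi_j=0$. Moreover,
$$|\nabla^p(M-v_iv_i^*)|\le c\,e_i\delta^{-p},\qquad p=0,1,2 .$$
Only a bounded number of blocks are non-zero on $U_i$, so no constant depends on $\dim\mathbb V$.

For small $\eps$, the spectral projection $\Pi$ of $M$ onto the eigenvalues larger than $1/2$ is smooth and has rank $m$. By its contour integral formula, it satisfies the same estimate as $M$. Hence $\tilde v_i=\Pi v_i(v_i^*\Pi v_i)^{-1/2}$ is an orthonormal frame of the bundle $\tilde E={\rm im}\,\Pi$ over $U_i\cap Q$, and
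\begin{equation}\label{vtilde}
|\nabla^p(\tilde v_i-v_i)|\le c\,e_i\delta^{-p},\qquad p=0,1,2 .
\end{equation}
Give $\tilde E$ the connection $\Pi d$. In the frame $\tilde v_i$ its form is $\omega_i=\tilde v_i^*d\tilde v_i$. Since $v_i^*dv_i=0$, we have $\delta|\omega_i|+\delta^2|\nabla\omega_i|\le ce_i$. So its curvature satisfies $|\tilde F|\le ce_i\delta^{-2}$ on $U_i\cap Q$. This implies
$$\int_{B(x,r)\cap Q}|\tilde F|^2dx\le c\,\eps\,r^{n-4}$$
for {\it all} balls: for $r\ge\delta$ sum over $i$, and for $r\le\delta$ use $\delta^{-4}r^n\le r^{n-4}$. As $\tilde E$ is trivial over $Q$, it has a frame $\tilde s$ whose connection form $\tilde A$ satisfies (\ref{coulomb}).

{\it Comparison.} Define $J:\mathbb V\to E$ by $J(\xi)=\sum\varphi_js_j\xi_j$. Its operator norm is at most one, and
$$Jv_i=\sum_j\varphi_j^2s_jh_{ji}=s_i+\sum_j\varphi_j^2s_j(h_{ji}-g_{ji}).$$
By (\ref{poinc}) and (\ref{vtilde}),
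$$\int_{U_i\cap Q}\big(|J\tilde v_i-s_i|^2+\delta^2|\nabla_A(J\tilde v_i)|^2\big)dx\le c\,e_i^2\delta^n .$$
Put $\sigma=J\tilde s$. On $U_i\cap Q$ we have $\tilde s=\tilde v_iq_i$ with $q_i\in O(m)$. Hence $\sigma=J\tilde v_iq_i$ and
$$\nabla_A\sigma-\sigma\tilde A=\big(\nabla_A(J\tilde v_i)-J\tilde v_i\,\omega_i\big)q_i .$$
Since $\sum_ie_i^2\delta^{n-2}\le c\eps\delta^2$, summation over $i$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{epsreg}]
Rescale the cube with centre $x_0$ and side $r/(8n)$ to $Q$. Because $r\le\ell(x_0)$, the derivatives of the rescaled $f$ are bounded by absolute constants. By (\ref{mono}), $\mu(B(x,s))\le c\eps_0s^{n-4}$ for $x\in Q$ and $s\le2$. A finite covering argument shows that, for fixed $\delta$ and large $k$, Lemma \ref{smoothing} applies to $A_k$ with $\eps=c\eps_0$. Let $\delta=\delta_k\to0$ slowly. A subsequence of the forms $\tilde A_k$ converges weakly in $W^{1,2}$ and strongly in $L^2$. Its limit $A$ satisfies (\ref{coulomb}), and $A_k$ converges weakly to $A$ in $Q$.

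To prove (\ref{curvconv}), we use the identity
$$d(\sigma_k^*\nabla_{A_k}\sigma_k)=(\nabla_{A_k}\sigma_k)^*\wedge\nabla_{A_k}\sigma_k+\sigma_k^*F_k\sigma_k .$$
The left side tends to $dA$ in distributions. The first term on the right tends to $A^*\wedge A=-A\wedge A$ in $L^1$, and the last term is bounded in $L^2$.

Next let $\beta$ be a smooth $\mathfrak{so}(m)$-valued one-form supported inside $Q$. Let $\chi_k$ be cut-offs that vanish near the thin sets and tend to $1$ in $W^{1,2}$. The forms $\beta_k=\chi_k\sigma_k\beta\sigma_k^*$ are uniformly bounded, and
$$d_{A_k}\beta_k-\sigma_k(d_A\beta)\sigma_k^*\to0\qquad\mbox{in }L^2 .$$
Let $b_k$ be the orthogonal projection of $\beta_k$ onto the adjoint bundle. This projection is parallel and fixes $F_k$. So (\ref{outervar}) and (\ref{curvconv}) give $\int e^f\langle F_A,d_A\beta\rangle dx=0$, which is the weak form of (\ref{exp}).

It remains to prove regularity. Since $d^*A=0$, the equation gives
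\begin{equation}\label{lap}
|\Delta A|\le Vw,\qquad V=c\,(|\nabla A|+|A|^2)1_Q,\qquad w=(1+|A|^2)^{1/2}.
\end{equation}
Hence $-\Delta w\le Vw$. For $q\ge1$ and a cut-off $\zeta$, test this with $\zeta^2w\min(w,N)^{2q-2}$. For $u=w\min(w,N)^{q-1}$ we get
$$\int|\nabla(\zeta u)|^2dx\le c(q)\int(V\zeta^2+|\nabla\zeta|^2)u^2dx .$$
By (\ref{coulomb}) and (\ref{FP}), we can fix $\eps_0$ so that the term with $V$ is absorbed for all $q\le2n$. Letting $N\to\infty$, we see that $w\in L^{2q}_{loc}$ implies $w\in L^{2qn/(n-2)}_{loc}$ for such $q$. Thus $A\in L^{4n}_{loc}$. Since $4n>n$, finitely many applications of the $L^p$ estimates to (\ref{lap}) give $A\in W^{2,p}_{loc}$ for some $p>n$. Schauder theory then gives smoothness. All these interior estimates are uniform.
\end{proof}

Define the closed set
$$\Sigma=\{x\in\R^n:\ \Theta(\mu,x)\ge\eps_0\}.$$
Cover its complement by countably many balls from Proposition \ref{epsreg}, and take a diagonal subsequence. On the overlap of two balls, with maps $\sigma_k,\sigma_k'$ and limits $A,A'$, the bounded functions $g_k=\sigma_k^*\sigma_k'$ satisfy
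$$dg_k+Ag_k-g_kA'\to0\qquad\mbox{in }L^2 .$$
A subsequence converges a.e.\ to an $O(m)$-valued solution of $dg=gA'-Ag$, which is therefore smooth. These limits form a cocycle, because $\sigma_k\sigma_k^*\to I$. We obtain a Euclidean bundle $E$ over $\R^n\setminus\Sigma$ with a smooth connection $A$.

To recover the structure group, we use that $G$ is the stabilizer in $O(m)$ of a vector $w_0$ in some representation \cite[Chapter 0, Theorem 5.2]{Bredon}. The representation may be taken to be a finite sum of tensor powers of $\R^m$. Each $E_k$ carries a parallel tensor $w_k$ that equals $w_0$ in every $G$-frame. Apply $\sigma_k^*$ to each factor of $w_k$. The resulting functions are bounded, their distance to the orbit $O(m)w_0$ tends to zero in $L^2$, and so do their $A$-covariant derivatives. A subsequence converges a.e.\ to a parallel tensor $w$ on $E$ with values in that orbit. This tensor reduces $E$ and $A$ to the group $G$.

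We have thus constructed a smooth $G$-connection $A$ on $\R^n\setminus\Sigma$ which solves (\ref{exp}). By (\ref{curvconv}),
\begin{equation}\label{lsc}
|F_A|^2dx\le\mu .
\end{equation}

\section{The Singular Set}

By (\ref{coer}), for large $|x|$,
\begin{equation}\label{far}
\ell(x)^{4-n}\mu(B(x,\ell(x)))\le c|x|^{-8}+c|x|^{n-4}e^{-|x|^2/4}.
\end{equation}
In view of (\ref{mono}), the set $\Sigma$ is therefore compact.

\begin{pro}\label{size}
The set $\Sigma$ is empty if $n=4$, finite if $n=5$, and of Hausdorff dimension at most $n-5$ if $n\ge6$.
\end{pro}

Put $\mu_{x,r}(Y)=r^{4-n}\mu(x+rY)$, and define $T_{x,r}$ in the same way. Let $\mathcal M$ be the set of weak limits of $(\mu_{x_j,r_j},T_{x_j,r_j})$ with $r_j\to0$ and ${\rm dist}(x_j,\Sigma)\to0$. By (\ref{mono}) such sequences are locally bounded. The set $\mathcal M$ is closed under translations, rescalings and weak limits, and its elements satisfy (\ref{stat}) with zero right side.

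The main point is to exclude concentration on a plane. We do this by a comparison argument of the kind used by Lin \cite{Lin} for defect measures of maps.

\begin{lemma}\label{noplane}
Let $d=n-4$. There is no $(\mu',T')\in\mathcal M$ for which $\mu'$ is the restriction of $\vartheta\HH^d$ to a $d$-dimensional subspace, with a constant $\vartheta>0$.
\end{lemma}

\begin{proof}
Suppose there is one, and assume first that $d\ge1$. Write $x=(y,z)\in\R^d\times\R^4$, the subspace being $\{z=0\}$. A diagonal argument gives rescalings of a subsequence, again called $A_k$, whose measures converge to $(\mu',T')$ and for which the rescaled errors $\gamma_k$ still tend to zero. By (\ref{almost}), for each compact $K$ and all admissible $A_k'$ equal to $A_k$ outside $K$,
\begin{equation}\label{quasi}
\int_K|F_k|^2dx\le2\int_K|F_{A_k'}|^2dx+o(1).
\end{equation}

Let $F_k^y$ denote the components of $F_k$ with at least one $y$-index. Testing the identity for $(\mu',T')$ with $X=\varphi(x)(0,z)$ shows that the trace of $T'$ over the $z$-directions is already $2\mu'$. Hence
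\begin{equation}\label{Fy}
F_k^y\to0\ \mbox{ in }L^2_{loc}(\R^n),\qquad F_k\to0\ \mbox{ in }L^2_{loc}(\{z\ne0\}).
\end{equation}
Fix a large $R$ and put
$$K_i=\{|y|\le R+2+i,\ |z|\le i\},\qquad i=1,2,3 .$$
We shall change $A_k$ inside $K_3$ so that its energy there is at most $c\vartheta R^{d-1}+o(1)$, with $c$ independent of $R$. The energy of $A_k$ in $K_3$ tends to a constant times $\vartheta(R+5)^d$, so for large $R$ this contradicts (\ref{quasi}).

{\it Step 1: reduction to one slice.} Take a cut-off $\chi=\chi_1(y)\chi_2(z)$ equal to one on $K_1$ and supported in $K_2$. Take another cut-off $\psi$ equal to one near $K_2$, supported inside $K_3$, with $|\nabla\psi|\le c$. For $\xi\in\R^d$ with $|\xi|<c_0$, where $c_0$ is small and independent of $R$, put
$$\Psi_\xi(y,z)=\big((1-\chi)y+\psi\xi,\ z\big).$$
Outside $K_2$ this agrees with a diffeomorphism $C^1$-close to the identity, and outside $K_3$ it is the identity.

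For $x$ near $K_2$, the map $(y,z,\xi)\mapsto(y,\Psi_\xi(y,z))$ is a diffeomorphism onto its image, and $\HH^{2d}(\R^d\times S_k)=0$. By Eilenberg's inequality \cite[2.10.25]{Federer}, $\HH^d(\Psi_\xi^{-1}(S_k))=0$ for a.e.\ $\xi$. Also, for a.e.\ $\xi$ the slice $\{\xi\}\times\R^4$ misses $S_k$.

Since $\Psi_\xi$ preserves $z$,
$$|\Psi_\xi^*F_k|\le\big(|F_k|+c(R)|F_k^y|\big)\circ\Psi_\xi .$$
For $(y,z)\in K_2$ and $g\ge0$, the mean of $g(\Psi_\xi(y,z))$ over $\xi$ is at most
$$c\int_{|y'-(1-\chi)y|<1}g(y',z)\,dy' .$$
By (\ref{Fy}), the terms with $F_k^y$ and the part of $K_2$ where $|z|\ge1$ contribute $o(1)$ to the mean energy. For $|z|\le1$, the function $\chi$ does not depend on $z$. So for each $y$ the mean of $\int_{|z|\le1}|F_k|^2\circ\Psi_\xi\,dz$ is at most $c\vartheta$, once $k$ is large. On $K_3\setminus K_2$ we simply change variables. By Chebyshev's inequality, we can choose $\xi=\xi_k$ so that $\Psi_\xi^*A_k$ is admissible and the following holds:
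\begin{itemize}
\item the energy of $\Psi_\xi^*A_k$ in $K_3\setminus K_1$ is at most $c\vartheta R^{d-1}$;
\item the restriction $a_k$ of $A_k$ to $\{\xi\}\times\{|z|\le1\}$ is smooth, has energy at most $c\vartheta$, and has energy $o(1)$ in $\{1/8\le|z|\le1\}$.
\end{itemize}
On $K_1$ the connection $\Psi_\xi^*A_k$ is just $a_k(z)$. All further changes take place inside $K_1$.

{\it Step 2: a flat collar.} Choose $\varrho=\varrho_k\in(1/8,1/4)$ with $\int_{|z|=\varrho}|F_{a_k}|^2\to0$. By Uhlenbeck's compactness theorem \cite{Uhlenbeck}, connections on $S^3$ with curvature bounded in $L^2$ subconverge weakly in $W^{1,2}$ after $W^{2,2}$ gauge transformations. Here the limit is flat, hence trivial. In dimension three the embedding $W^{1,2}\subset L^4$ is compact, and $W^{2,2}$ gauge transformations can be approximated by smooth ones. So the restriction of $a_k$ to $\{|z|=\varrho\}$ tends to zero in $L^4$ in suitable smooth frames.

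For $0\le t\le1/2$, let $p_t:[0,1]\to[0,1]$ be the continuous function which is the identity on $[0,\varrho]\cup[7/8,1]$, constant on $[\varrho,\varrho+t]$, and affine on $[\varrho+t,7/8]$. Let $t(y)$ be smooth with bounded gradient, equal to $1/2$ for $|y|\le R+5/2$, and zero near $|y|=R+3$. Pull $a_k$ back by
$$(y,z)\mapsto p_{t(y)}(|z|)\,z/|z| .$$
We smooth this map in a small neighbourhood of its creases, keeping its Lipschitz constant bounded and keeping it independent of $y$ for $|y|\le R+2$. As $a_k$ is smooth, this changes the energy as little as we wish.

For every $y$, the new connection has energy at most $c\vartheta$ in $\{|z|\le1\}$ and $o(1)$ in $\{1/3\le|z|\le1\}$. On $\{|y|\le R+2,\ 1/3\le|z|\le1/2\}$ it is pulled back from the sphere. So there it has a connection form $\omega_k(z)$ that tends to zero in $L^4$.

Replace $\omega_k$ by $\zeta\omega_k$, where $\zeta=1-\zeta_1(y)\zeta_2(z)$. Here $\zeta_1$ equals one for $|y|\le R+3/2$ and is supported in $\{|y|<R+2\}$, while $\zeta_2$ equals one near $|z|=2/5$ and is supported in $\{1/3<|z|<1/2\}$. Since
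$$F_{\zeta\omega}=\zeta F_\omega+d\zeta\wedge\omega+(\zeta^2-\zeta)\,\omega\wedge\omega ,$$
this costs $o(1)$. On $\{|y|\le R+3/2,\ |z|\le2/5\}$ we now have a connection $a_k'(z)$ of energy at most $c\vartheta$, whose form vanishes near $|z|=2/5$ in the chosen frame. Using that frame, extend $a_k'$ trivially to $\R^4$.

{\it Step 3: removal of the core.} Let $\lambda(y)\in(0,1]$ be smooth on $\{R<|y|\le R+1\}$ with bounded gradient, equal to $|y|-R$ near $|y|=R$, and equal to one near $|y|=R+1$. On $\{|y|\le R+1,\ |z|\le2/5\}$, replace the connection by the pullback of $a_k'$ under $(y,z)\mapsto z/\lambda(y)$ where $|y|>R$, and by the trivial connection where $|y|\le R$.

The pieces fit together smoothly, by means of the chosen frame, except on $\{|y|=R,\ z=0\}$. That set has dimension $d-1$. The curvature of the pullback is supported in $\{|z|\le\lambda\}$ and is bounded by $c\lambda^{-2}|F_{a_k'}|(z/\lambda)$. So its square has integral at most $c\vartheta$ with respect to $z$.

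The final connection is admissible. Its energy in $K_1$ is $o(1)$ over $\{|y|\le R\}$ and at most $c\vartheta R^{d-1}$ over $\{R\le|y|\le R+3\}$. This is the required competitor.

If $d=0$, the variable $y$ is absent and $A_k$ is smooth. We carry out Step 2 with $a_k=A_k$ and put the trivial connection on $\{|z|\le2/5\}$. The competitor has energy $o(1)$ in the unit ball, which again contradicts (\ref{quasi}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{size}]
We use Federer's dimension reduction, see \cite[Appendix A]{Simon}. For $(\mu',T')\in\mathcal M$, formula (\ref{price}) holds without its last term. So the ratios $r^{4-n}\mu'(B(x,r))$ are non-decreasing. By this and (\ref{mono}), the density is upper semicontinuous jointly in the measure and the point. Hence points of density at least $\eps_0$, which we call singular, converge to singular points.

For a tangent pair $(\mu'',T'')$ at a point, the ratios centred at the origin are constant. Then (\ref{price}) gives $x_ix_jT''_{ij}=0$, and so $x_jT''_{ij}=0$, because $T''\ge0$. Testing with $X=\varphi(x)x$ gives
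$$\int\big((n-4)\varphi+x\cdot\nabla\varphi\big)d\mu''=0 .$$
Thus $\mu''$ is homogeneous, that is, $\mu''_{0,r}=\mu''$ for all $r>0$.

These are the hypotheses of the reduction argument. If a singular set has positive $\HH^s$ measure, then at $\HH^s$-a.e.\ point of it there is a tangent measure with the same property. Blowing up a homogeneous measure at a point off its subspace of translation invariance enlarges that subspace. If $\Sigma$ has an accumulation point, some tangent measure has a singular point other than the origin.

So, if the proposition fails, some element of $\mathcal M$ is homogeneous, non-zero, and invariant under a subspace of dimension $n-4$. It is the product of Lebesgue measure on this subspace with a dilation invariant Radon measure on $\R^4$. The latter must be a point mass at the origin, which contradicts Lemma \ref{noplane}.
\end{proof}

\section{Existence}

We now prove Theorem \ref{existence}. By Proposition \ref{size} and (\ref{lsc}), the connection $A$ from Section 3 is an admissible solution of (\ref{exp}) with a singular set of the stated size. It remains to verify its behaviour at infinity.

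By (\ref{far}), Proposition \ref{epsreg} applies with $r=\ell(x)$ when $|x|$ is large, and we may use these balls in the covering of Section 3. So, for some $\rho_1>\rho$,
\begin{equation}\label{poly}
|\nabla_A^jF_A|\le c_j|x|^{2+j},\qquad|x|\ge\rho_1 .
\end{equation}

By (\ref{coer}), we may assume that $\alpha_k\rightharpoonup\alpha$ and $\Phi_k\rightharpoonup\Phi$ in $L^2(D,e^fdx)$. In each ball of the covering that lies in $D$, the maps $\sigma_k^*\theta_k$ are bounded in $W^{1,2}\cap L^\infty$. A subsequence converges a.e. The limits are isometries, are compatible with the transition functions, and take the tensor defining the $G$-structure of $\bar E$ to $w$. So they define a $W^{1,2}_{loc}$ isomorphism of $G$-bundles $\theta:\bar E\to E$ over $\{|x|>\rho_1\}$. Passing to the limit with the help of (\ref{curvconv}), we find
\begin{equation}\label{theta}
\nabla\theta=\theta\alpha,\qquad\iota_x\alpha=0,\qquad F_A\theta-\theta\bar F=\theta\Phi .
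\end{equation}

Call a function {\it negligible} if its $L^2$ norm on $\{R<|x|<2R\}$ decays faster than every power of $R$. We claim that all the tensors
$$Y_j=(\nabla_A^jF_A)\theta-\theta\,\nabla_{\bar A}^j\bar F$$
are negligible. This is true for $Y_0$, and $\alpha$ is negligible too. By (\ref{poly}) and (\ref{theta}), each $Y_j$ grows at most polynomially, and
$$|\nabla Y_j-Y_{j+1}|\le c_j|x|^{2+j}|\alpha| .$$
Let $\zeta$ be a cut-off adapted to the annulus. Replace one factor in $\int\zeta^2|Y_{j+1}|^2dx$ by $\nabla Y_j$ and integrate by parts. For some $N_j$ this gives
$$\int\zeta^2|Y_{j+1}|^2dx\le c_jR^{N_j}\big(\|Y_j\|_{L^2({\rm supp}\,\zeta)}+\|\alpha\|_{L^2({\rm supp}\,\zeta)}\big),$$
and the claim follows by induction.

The scalar function $|\nabla_A^jF_A|-|\nabla_{\bar A}^j\bar F|$ is thus negligible, and its gradient grows at most polynomially. So it decays pointwise faster than every power of $|x|$. Therefore $|\nabla_A^jF_A|\le c_j|x|^{-2-j}$, and equation (\ref{exp}) gives
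\begin{equation}\label{radial}
|\nabla_A^j(\iota_xF_A)|\le c_j|x|^{-3-j}.
\end{equation}

Identify the restrictions of $E$ to the spheres $\{|x|=r\}$, $r>\rho_1$, by radial parallel transport. Then $A$ becomes a path $a(r)$ of connections on a fixed bundle over the unit sphere, and $r\partial_ra(r)$ is the restriction of $\iota_xF_A$. By (\ref{radial}), this form is $O(r^{-2})$ on the unit sphere, together with all its derivatives with respect to $\nabla_{a(r)}$ and $r\partial_r$. By induction on the order, the same holds with a fixed reference connection in place of $a(r)$. Hence there is a smooth connection $a(\infty)$ such that
\begin{equation}\label{rate}
a(r)-a(\infty)=O(r^{-2}),
\end{equation}
with all such derivatives.

In the same way $\bar A$ is a path $\bar a(r)$, and $\bar a(r)\to a$. Since $\iota_x\alpha=0$, the map $\theta$ does not depend on $r$. On the unit sphere, $\theta^*a(r)-\bar a(r)$ has pointwise norm $r|\alpha|$. This tends to zero in $L^2(S^{n-1})$ along a sequence of radii, so $\theta^*a(\infty)=a$. Thus $\theta$ is parallel with respect to smooth connections, and hence smooth. Now $\theta^*A-A_0=\theta^*a(r)-\theta^*a(\infty)$ has no radial component, and (\ref{rate}) is exactly (\ref{asym}). Theorem \ref{existence} is proved.

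\section{Non-uniqueness}

We prove Theorem \ref{nonunique}. Since $A_0$ solves (\ref{exp}), we may take $\bar A=A_0$, with $\tau=0$. Let $A'$ agree with $A_0$ outside $B(R)$ and have smaller energy inside. Its pullback $A'_\lambda$ under $x\mapsto x/\lambda$ belongs to $\mathcal A$, and
$$\EE(A_\lambda')=\lambda^{n-4}\int_{B(R)}e^{\lambda^2f}\big(|F_{A'}|^2-|F_{A_0}|^2\big)dx<0$$
for small $\lambda$. So $\inf_{\mathcal A}\EE<0$.

Let $A$ be the expander obtained from a minimizing sequence, and suppose that $\iota_xF_A\equiv0$. The Bianchi identity gives $\nabla_xF_A+2F_A=d_A\iota_xF_A=0$. So $|x|^2|F_A|$ is constant along almost every ray, and (\ref{asym}) implies that $|F_A|=|F_{A_0}|$ a.e.

The last term in (\ref{outer}) vanishes, because $\tau=0$ and $\nabla\eta$ is radial. Hence
$$\EE(A_k)\ge\int(1-\eta)e^f\big(|F_k|^2-|F_{A_0}|^2\big)dx .$$
By (\ref{lsc}), the limit of the right side is non-negative. This contradicts $\inf\EE<0$.

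\section{Appendix}

Here we prove Proposition \ref{background}. Let $\nabla$ and $\Delta$ be the covariant derivative and the rough Laplacian of $A_0$. Let $r=|x|$ and
$$\delta_A=d_A^*-\tfrac12\iota_x=e^{-f}d_A^*e^f .$$
For large $R$ we look for $A=A_0+b$ on $\{r\ge R\}$, with $b=0$ on $\{r=R\}$, such that
\begin{equation}\label{deturck}
\delta_AF_A+d_A\delta_{A_0}b=0 .
\end{equation}
Since $\iota_xF_{A_0}=0$, we have $\iota_xF_A+d_A\iota_xb=\nabla_xb+b$. With the Weitzenb\"ock formula, (\ref{deturck}) becomes
\begin{equation}\label{Lb}
Lb:=-\Delta b-\tfrac12\nabla_xb-\tfrac12b=-d_{A_0}^*F_{A_0}+N(b),
\end{equation}
$$N(b)=F_{A_0}\#b+b\#\nabla b+b\#b\#b ,$$
where $\#$ stands for bilinear operations with constant coefficients. Note that $|d_{A_0}^*F_{A_0}|\le cr^{-3}$.

We start with the linear problem $Lb=h$, where $h$ is continuous and $|h|\le Hr^{-3}$. Let $L_0=-\Delta-\frac12r\partial_r-\frac12$ be the corresponding scalar operator. By Kato's inequality, $L_0|b|\le|Lb|$. For $r\ge3$,
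$$L_0r^{-3}=r^{-3}+3(n-5)r^{-5}\ge\tfrac12r^{-3},\qquad L_0r^{-2}=\tfrac12r^{-2}+2(n-4)r^{-4}>0 .$$
As $L_0$ has a positive supersolution, the maximum principle holds. So the Dirichlet problem on $\{R<r<R'\}$ with zero boundary values is uniquely solvable, and $|b|\le2Hr^{-3}$.

On balls $B(x,1/|x|)$ rescaled to unit size, the coefficients of $L$ are bounded and the boundary is uniformly smooth. The interior and boundary $W^{2,p}$ estimates give $|\nabla b|\le cHr^{-2}$, with $c$ independent of $R$. Letting $R'\to\infty$, we obtain a solution on $\{r\ge R\}$ with
$$\|b\|:=\sup\big(r^3|b|+r^2|\nabla b|\big)\le cH .$$
Comparison with small multiples of $r^{-2}$ shows that it is the only solution of finite norm.

If $\|b\|,\|b'\|\le M$, then $r^3|N(b)-N(b')|\le c(M)R^{-2}\|b-b'\|$. For $M$ large, and then $R$ large, the contraction principle gives a solution of (\ref{Lb}) with $\|b\|\le M$. It is smooth for $r>R$.

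To estimate higher derivatives, let $\beta(\cdot,t)$ be the pullback of $b$ under $x\mapsto x/\sqrt t$. On $\{1<|x|<4\}\times(0,R^{-2})$ it satisfies
$$\partial_t\beta-\Delta\beta=-d_{A_0}^*F_{A_0}+N(\beta),\qquad|\beta|\le ct,\qquad|\nabla\beta|\le c .$$
By local parabolic regularity with zero initial data, $\beta$ is smooth up to $t=0$ near $\{|x|=2\}$. Hence $|\nabla^j\beta|\le c_jt$ there, which means that $|\nabla^jb|\le c_jr^{-3-j}$ for large $r$.

Next we estimate the error $\tau=\delta_AF_A=-d_A\psi$, where $\psi=\delta_{A_0}b=O(r^{-2})$. Every connection satisfies $\delta_A\delta_AF_A=0$. So $\delta_Ad_A\psi=0$, and $(\Delta+\frac12r\partial_r)|\psi|\ge0$. The function
$$\int_r^\infty s^{1-n}e^{-s^2/4}ds$$
is a positive solution of the corresponding equation. As $\psi\to0$ at infinity, the maximum principle gives $|\psi|\le ce^{-f}$. The Caccioppoli inequality
$$\int e^f\zeta^2|d_A\psi|^2dx\le4\int e^f|\nabla\zeta|^2|\psi|^2dx$$
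now gives (\ref{tau}).

We remove the radial component of $b$ by the gauge transformation $g$ with $\partial_rg=-b(\partial_r)g$ and $g\to I$ at infinity. It satisfies $|\nabla^j(g-I)|\le c_jr^{-2-j}$. So it preserves the bounds on $b$, and it does not change $|\tau|$.

Finally, we multiply $b$ by a cut-off that equals one near infinity and vanishes on a large ball. For $n\ge5$ this defines $\bar A$, since $|F_{A_0}|\in L^2_{loc}$. For $n=4$, the bundle over $S^3$ is trivial because $\pi_2(G)=0$, and we also cut off the connection form of $A_0$ near the origin. Proposition \ref{background} is proved.

\begin{thebibliography}{99}

\bibitem{BW} J. Bernstein, L. Wang, Relative expander entropy in the presence of a two-sided obstacle and applications, arXiv:1906.07863.

\bibitem{Bredon} G. Bredon, {\it Introduction to Compact Transformation Groups}, Academic Press, 1972.

\bibitem{Calderon} C. P. Calder\'on, Existence of weak solutions for the Navier--Stokes equations with initial data in $L^p$, Trans. Amer. Math. Soc. 318 (1990), 179--200.

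\bibitem{CR} R. Caniato, T. Rivi\`ere, Coulomb gauges and regularity for stationary weak Yang--Mills connections in supercritical dimension, arXiv:2411.19910.

\bibitem{CD} J. R. Carri\'on, M. Dadarlat, Almost flat K-theory of classifying spaces, arXiv:1503.06170.

\bibitem{CCH} J. Casey, C. H. Chan, M.-C. Hong, The Yang--Mills flow in vector bundles over higher dimensional Riemannian manifolds, arXiv:2610.38124.

\bibitem{Deruelle} A. Deruelle, A relative entropy for expanders of the harmonic map flow, arXiv:1807.00140.

\bibitem{DL} A. Deruelle, T. Lamm, Existence of expanders of the harmonic map flow, arXiv:1801.08012.

\bibitem{DS} A. Deruelle, F. Schulze, Generic uniqueness of expanders with vanishing relative entropy, arXiv:1812.08504.

\bibitem{Ding} Q. Ding, Minimal cones and self-expanding solutions for mean curvature flows, arXiv:1503.02612.

\bibitem{Federer} H. Federer, {\it Geometric Measure Theory}, Springer, 1969.

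\bibitem{Fefferman} C. Fefferman, The uncertainty principle, Bull. Amer. Math. Soc. 9 (1983), 129--206.

\bibitem{Gastel} A. Gastel, Nonuniqueness for the Yang--Mills heat flow, J. Differential Equations 187 (2003), 391--411.

\bibitem{Ilmanen} T. Ilmanen, {\it Lectures on Mean Curvature Flow and Related Equations}, Trieste, 1995.

\bibitem{JS} H. Jia, V. \v Sver\'ak, Local-in-space estimates near initial time for weak solutions of the Navier--Stokes equations and forward self-similar solutions, Invent. Math. 196 (2014), 233--265.

\bibitem{Lin} F.-H. Lin, Mapping problems, fundamental groups and defect measures, Acta Math. Sin. 15 (1999), 25--52.

\bibitem{MR} Y. Meyer, T. Rivi\`ere, A partial regularity result for a class of stationary Yang--Mills fields in high dimension, Rev. Mat. Iberoamericana 19 (2003), 195--219.

\bibitem{PR1} M. Petrache, T. Rivi\`ere, The resolution of the Yang--Mills Plateau problem in super-critical dimensions, arXiv:1306.2010.

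\bibitem{PR2} M. Petrache, T. Rivi\`ere, The space of weak connections in high dimensions, arXiv:1812.04432.

\bibitem{Price} P. Price, A monotonicity formula for Yang--Mills fields, Manuscripta Math. 43 (1983), 131--166.

\bibitem{SS} G. Seregin, V. \v Sver\'ak, On global weak solutions to the Cauchy problem for the Navier--Stokes equations with large $L_3$-initial data, Nonlinear Anal. 154 (2017), 269--296.

\bibitem{Simon} L. Simon, {\it Lectures on Geometric Measure Theory}, Australian National University, 1983.

\bibitem{Approx} Smooth approximations of the Yang--Mills flow in higher dimensions, preprint, arXiv:2612.47847.

\bibitem{TT} T. Tao, G. Tian, A singularity removal theorem for Yang--Mills fields in higher dimensions, J. Amer. Math. Soc. 17 (2004), 557--593.

\bibitem{Uhlenbeck} K. Uhlenbeck, Connections with $L^p$ bounds on curvature, Comm. Math. Phys. 83 (1982), 31--42.

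\bibitem{Weinkove} B. Weinkove, Singularity formation in the Yang--Mills flow, arXiv:math/0210128.

\end{thebibliography}
\end{document}
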